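\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypo}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ran}{\operatorname{Ran}}

\begin{document}

\title{The dressed electron in lattice quantum electrodynamics\\ is an infraparticle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study non-compact quantum electrodynamics on the three-dimensional cubic lattice, in Hamiltonian form, with a Wilson--Dirac field of any positive bare mass and any nonzero charge. Pair creation is retained and there is no infrared cutoff. We prove that, in infinite volume, the energy-momentum spectral measure of the gauge invariant electron field gives zero weight to every curved mass shell. By this we mean the graph of an almost everywhere differentiable dispersion relation whose gradient is not constant on any set of positive measure. The electron propagator therefore has no pole along such a shell. Neither uniqueness of the vacuum nor the existence of an asymptotic electric flux is assumed. The main estimate states that, at every coupling, the vacuum does not completely screen weak external charges.

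\medskip\noindent
\textbf{AMS} classification numbers: \textbf{81V10, 81T25, 81Q10}
\end{abstract}

\tableofcontents

\section{Introduction}

The system studied here is a Dirac field of mass $m>0$ on the lattice $\Z^3$, coupled with strength $q$ to a non-compact quantized electromagnetic field. Time is continuous. In the temporal gauge the Hamiltonian is formally
\begin{equation}\label{formal}
H=\frac12\sum_{\text{links}}E^2+\frac12\sum_{\text{plaquettes}}(dA)^2+\psi^*h(A)\psi ,
\end{equation}
where $A$ is a real vector potential, $E$ is its conjugate momentum and $h(A)$ is the Wilson--Dirac operator. Physical states obey Gauss' law $\operatorname{div}E=-q\rho$. A gauge invariant electron field must therefore carry an electric field extending to infinity. Dirac's choice \cite{Di} is
\[
\Phi=\psi_0\exp\Big(i\sum_b c_bA_b\Big),
\]
where $c$ is the Coulomb field of a point charge at the origin.

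Let $\mu$ be the joint spectral measure of energy and momentum in the state obtained by applying $\Phi$ to the vacuum. This is the K\"all\'en--Lehmann measure of the electron. For $q=0$ it is carried by the graph of the free dispersion relation. Since the work of Bloch and Nordsieck \cite{BN} it has been expected that, for $q\neq0$, soft photons dissolve this mass shell into the continuum, so that the electron is an infraparticle in the sense of Schroer \cite{Sc}. Our aim is to prove this for \eqref{formal}.

In the relativistic theory the infraparticle property was derived from general assumptions by Fr\"ohlich, Morchio and Strocchi \cite{FMS} and by Buchholz \cite{Bu86} (see also \cite{Bu82}). Buchholz assumes a local Poincar\'e invariant theory with charged states in which the asymptotic electric flux exists, is nonzero and has bounded fluctuations. No interacting model is known in which these assumptions can be checked.

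On the Euclidean lattice, Fr\"ohlich and Marchetti \cite{FM86,FM99} constructed the charged sectors of non-compact QED for heavy matter and bounded the mass of the charged states. They gave a heuristic argument for the infraparticle property, and in \cite[Remark 3.3]{FM99} they state it as an expectation for lattice electrons. A recent perturbative treatment of the continuum problem is \cite{SW}.

Unconditional theorems are known for models with a fixed number of charged particles: see Fr\"ohlich \cite{Fr} and Dam and Hinrichs \cite{DH} for Nelson's model, and Chen and Fr\"ohlich \cite{CF} for nonrelativistic QED. In the latter theory Hasler and Herbst \cite{HH} proved, for every nonzero coupling, that there is no ground state at a momentum where the energy is differentiable with nonzero gradient. The subject is reviewed in \cite{DD}. These proofs count photons in a Fock space. Once pair creation is present, the vacuum is itself an interacting massless state and there is no photon number to count. To our knowledge the infraparticle property has not been proved before in a gauge theory with pair creation in $3+1$ dimensions.

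We prove it for all $q\ne0$ and $m>0$ (theorem \ref{main}). The basic idea is due to Buchholz \cite{Bu86}. An observable at spatial infinity cannot depend on the momentum of the particle, whereas on a mass shell it has to move with the particle's velocity. In place of the electric flux we use a bounded observable, which measures the electrostatic energy of a weak test charge distribution far from the electron. It can be controlled by energy inequalities alone, and these follow from an estimate on the fermion determinant that is uniform in the gauge field. A separate argument, based on the anticommutation relations, makes it unnecessary to know that the vacuum is unique.

Several other ingredients are borrowed. Einstein causality is replaced by a Lieb--Robinson bound \cite{LR}, as in the scattering theory of \cite{BDN}, and we prove this bound by the method of \cite{NRSS}. Positivity of the Wilson determinant is classical \cite{Se}. Our lower bound on the energy of external charges is an operator version of the complex translations of \cite{MS}. Absence of screening in Euclidean lattice gauge models, in certain ranges of parameters, goes back to \cite{BS}.

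Two questions are left open. We do not exclude pieces of mass shell on which the velocity is constant, such as an exactly flat band; the theorem of \cite{HH} has a similar exception. Nor do we obtain the power law that is expected to replace the pole.

\section{Definition of the model and self-adjointness}

Throughout, $q\neq0$, $m>0$ and the Wilson parameter $r\ge0$ are fixed. We work on the torus $\Lambda=(\Z/L\Z)^3$, $L\ge3$, and later let $L\to\infty$. Constants denoted by $C$ do not depend on $L$. Scalar products are antilinear in the first argument.

\subsection{The Wilson--Dirac operator}

The link $b=(x,j)$ joins $x$ to $x+\hat\jmath$. Distances between links are Euclidean distances between their base points. Let $\mathcal A$ be the space of real functions on links, with the $\ell^2$ scalar product $(\cdot,\cdot)$ and norm $\|\cdot\|$. We write $(\nabla u)_{x,j}=u(x+\hat\jmath)-u(x)$, and $d$ is the lattice curl. The space $\mathcal C=\ker d$ is the sum of the gradients and of the three-dimensional space of constant fields. Its orthogonal complement is denoted by $\mathcal A_T$.

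Let $\alpha_1,\alpha_2,\alpha_3,\beta,\alpha_5$ be mutually anticommuting Hermitian $4\times4$ matrices of square one. On $\ell^2(\Lambda;\C^4)$ we set $(S_j\xi)(x)=e^{-iqA_{x,j}}\xi(x+\hat\jmath)$ and
\[
h(A)=\sum_{j=1}^3\alpha_j\frac{S_j-S_j^*}{2i}
+\beta\Big(m+r\sum_{j=1}^3\Big(1-\frac{S_j+S_j^*}2\Big)\Big).
\]
This operator is bounded uniformly in $A$ and $L$, and
\begin{equation}\label{dirac}
\alpha_5h(A)\alpha_5=-h(A),\qquad \beta h(A)+h(A)\beta\ge2m .
\end{equation}
The gauge group, including the large gauge transformations, is
\[
\Gamma=\{(a,g)\in\mathcal C\times U(1)^\Lambda:\ g(x+\hat\jmath)=e^{iqa_{x,j}}g(x)\}.
\]
For $(a,g)\in\Gamma$ we have $h(A+a)=gh(A)g^{-1}$.

\subsection{The model}

Let $\mathcal F$ be the fermionic Fock space over $\ell^2(\Lambda;\C^4)$, with annihilation operators $\psi_x=(\psi_{x,1},\dots,\psi_{x,4})$. The symbol $\psi^\sharp_x$ stands for any one of these components or its adjoint. We put $\rho_x=\psi_x^*\psi_x-2$ and $\rho(u)=\sum_xu(x)\rho_x$.

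It is convenient to allow arbitrary static external charges. We therefore use the orthogonal direct sum
\[
\HH_L=\bigoplus_{\sigma\in\mathcal C}e^{i(\sigma,A)}L^2(\mathcal A_T;\mathcal F).
\]
Let $E_b=-i\partial/\partial A_b$. For $\lambda\in\mathcal A$, the operator $E(\lambda)=\sum_b\lambda_bE_b$ is self-adjoint on $\HH_L$ and $V(\lambda)=e^{i(\lambda,A)}$ is unitary. The Hamiltonian is
\[
\widehat H=H_{ph}+\psi^*h(A)\psi,\qquad H_{ph}=\tfrac12\|E\|^2+\tfrac12\|dA\|^2 .
\]

\subsection{Self-adjointness and gauge sectors}

On the summand labelled by $\sigma$, the operator $H_{ph}$ is $\frac12\|\sigma\|^2$ plus a nondegenerate harmonic oscillator. The fermionic term is bounded. Hence $\widehat H$ is self-adjoint on the domain of $H_{ph}$.

An element $(a,g)\in\Gamma$ acts by $F(A)\mapsto\hat gF(A-a)$, where $\hat g=\prod_xg(x)^{\rho_x}$. This action commutes with $\widehat H$ and with $E$. It decomposes $\HH_L$ into the direct sum of its eigenspaces $\HH_{L,\chi}$, where $\chi$ runs through the characters of $\Gamma$.

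The translations $a$ occurring in $\Gamma$ have a fundamental domain $\mathcal D\subset\mathcal A$, which is the product of $\mathcal A_T$ and a cube of constant fields. By Fourier series, $\HH_{L,\chi}$ is the space of functions $F:\mathcal A\to\mathcal F$ that are square integrable on $\mathcal D$ and satisfy
\begin{equation}\label{bloch}
F(A-a)=\chi(a,g)\,\hat g^{-1}F(A).
\end{equation}
In this space $\sigma$ ranges over finitely many translates of a lattice of rank three. Thus $e^{-t\widehat H}$ is of trace class on $\HH_{L,\chi}$ for $t>0$.

Let $E_0$ be the lowest eigenvalue of $\widehat H$ on $\HH_{L,1}$. We set $H=\widehat H-E_0$ and
\begin{equation}\label{Hlambda}
H(\lambda)=V(\lambda)^*HV(\lambda)=H+E(\lambda)+\tfrac12\|\lambda\|^2 .
\end{equation}
Lemma \ref{energy} below shows that $H\ge0$ on all of $\HH_L$ and that
\begin{equation}\label{comp}
0\le H(\lambda)\le2H+\|\lambda\|^2 .
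\end{equation}
The subspace on which Gauss' law holds, that is, $E(\nabla u)=q\rho(u)$ for all $u$, is denoted by $\HH_L^G$. It is the sum of the $\HH_{L,\chi}$ with $\chi(\nabla u,e^{iqu})=1$ for all $u$, and it reduces every $H(\lambda)$.

\subsection{The vacuum and the dressed electron}

Let $U(y)$, $y\in\Z^3$, be the lattice translations on $\HH_L$.

\begin{hypo}\label{Hvac}
The vacuum is given by unit vectors $\Omega_L\in\HH^G_L$ which are joint eigenvectors of the translations and satisfy $\|H^{1/2}\Omega_L\|\to0$ as $L\to\infty$.
\end{hypo}

We multiply $U$ by a character so that $U(y)\Omega_L=\Omega_L$. We then write $U(y)=e^{-iP\cdot y}$, where $P$ takes values in $\T^3=(\R/2\pi\Z)^3$.

One can choose ground states $\Omega^0_L\in\HH_{L,1}$ satisfying hypothesis \ref{Hvac}. We allow more general vectors because invariance under large gauge transformations prevents a charge from propagating on a torus (see \cite{LPRT}). The usual remedy is to localize the mean value $\bar A\in\R^3$ of the potential. This is achieved by
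\[
\Omega_L=n^{-3/2}\sum_{y\in\{0,\dots,n-1\}^3}e^{iqy\cdot\bar A}\,\Omega_L^0,\qquad n=\lfloor\sqrt L\rfloor .
\]
The terms lie in distinct sectors $\HH_{L,\chi}\subset\HH_L^G$. By \eqref{comp} their energies are at most $q^2|y|^2/L^3$, so hypothesis \ref{Hvac} holds.

\begin{hypo}\label{Hdress}
The dressing is given by fields $c^L\in\mathcal A$ with $\sup_L\|c^L\|<\infty$, which converge on each link to a field $c$ on $\Z^3$. Moreover
\[
\lim_{R\to\infty}R^2c_{\lfloor Rx\rfloor,j}=c_{\infty,j}(x)
\]
locally uniformly in $x\in\R^3\setminus\{0\}$, where the vector field $c_\infty$ is continuous, homogeneous of degree $-2$ and not identically zero.
\end{hypo}

The main example is the Coulomb field $c^L=-q\nabla G_L$, where $\nabla^*\nabla G_L=\delta_0-L^{-3}$. Boundedness and convergence follow from the Fourier series of $G_L$. The Green function of $\Z^3$ is $(4\pi|x|)^{-1}+O(|x|^{-3})$ \cite[Theorem 4.3.1]{LL}, so that $c_\infty(x)=qx/(4\pi|x|^3)$.

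A \emph{dressed field} is an operator
\[
\Phi=O\,V(c^L).
\]
Here $O$ is a fixed finite linear combination of products $V(\lambda)\psi^\sharp_{x_1}\cdots\psi^\sharp_{x_k}$, with $k$ odd and $\lambda$ finitely supported. Dirac's field $\psi_{0,1}V(-q\nabla G_L)$ and its adjoint are of this form.

Let $\mu_L$ be the joint spectral measure of $(H,P)$ in the vector $\Phi\Omega_L$. The commutators $[H,\psi_x^\sharp]$ are bounded uniformly in $L$. By interpolation, $\psi_x^\sharp$ is uniformly bounded for the energy norm $\|(H+1)^{1/2}\cdot\|$. By \eqref{comp}, so is $V(c^L)$. The measures $\mu_L$ thus have bounded mass and bounded mean energy, and they are tight. We denote by $\mu$ any weak limit point of $\mu_L$ as $L\to\infty$. It is a finite measure on $[0,\infty)\times\T^3$.

\section{Main results}

We write $|\cdot|$ and $dp$ for the normalized Lebesgue measure on $\T^3$. By lemma \ref{density} below, the momentum marginal of $\mu$ has a bounded density, so that $d\mu(\omega,p)=d\mu_p(\omega)\,dp$. A particle with dispersion relation $\varepsilon$ would appear as an atom of $\mu_p$ at $\varepsilon(p)$. The main theorem excludes this.

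\begin{theorem}\label{main}
Let $q\neq0$, $m>0$, $r\ge0$, and assume hypotheses \ref{Hvac} and \ref{Hdress}. Let $\varepsilon:\T^3\to\R$ be a Borel function, and let $N$ be a Borel set of points at which $\varepsilon$ is differentiable. Suppose that
\begin{equation}\label{curved}
|\{p\in N:\nabla\varepsilon(p)=w\}|=0\quad\text{for every }w\in\R^3 .
\end{equation}
Then, for every dressed field and every limit point $\mu$,
\[
\mu\big(\{(\varepsilon(p),p):p\in N\}\big)=0 .
\]
\end{theorem}

The proof occupies section \ref{proof}.

\begin{remark}
The shell need not lie at the bottom of the spectrum. For an arbitrary $\varepsilon$, condition \eqref{curved} holds after countably many level sets of $\nabla\varepsilon$ are removed. So on its set of differentiability a mass shell can carry only countably many velocities.
\end{remark}

\begin{remark}
For Dirac's field, the measures associated with $\Phi$ and $\Phi^*$ have total mass one together, since $\Phi^*\Phi+\Phi\Phi^*=1$. Both are supported in $\omega\ge m/2$, as one sees by taking $u=\pm m/2$ in \eqref{insul}.
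\end{remark}

In terms of the propagator, the theorem says that the wave function renormalization constant of the electron vanishes.

\begin{corollary}
Assume hypotheses \ref{Hvac} and \ref{Hdress}. Let $\varepsilon$ be of class $C^2$ on an open set $N\subset\T^3$, with a Hessian matrix that is nonzero almost everywhere. This holds, for instance, if $\varepsilon$ is real analytic and nonconstant on $\T^3$. Then, for almost every $p\in N$,
\[
\lim_{\eta\downarrow0}\ \eta\int\frac{d\mu_p(\omega)}{\omega-\varepsilon(p)-i\eta}=0 .
\]
\end{corollary}

\begin{proof}
The Hessian vanishes at the density points of each level set of $\nabla\varepsilon$, so \eqref{curved} holds. By dominated convergence the limit equals $i\mu_p(\{\varepsilon(p)\})$. This is zero almost everywhere on $N$ by theorem \ref{main}.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We first realize $\mu$ on a Hilbert space. Fix a subsequence along which $\mu_L\to\mu$, and a free ultrafilter on it. Consider the sequences $\xi_L\in\HH_L$ that are bounded in the energy norm, with the scalar product $\lim\langle\xi_L,\xi_L'\rangle$ along the ultrafilter. Dividing by the null vectors and completing, we get a Hilbert space $\HH$.

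A sequence of operators defines a bounded operator on $\HH$ whenever these operators and their adjoints are uniformly bounded, both for the Hilbert norm and for the energy norm. This applies to $\psi^\sharp_x$, $U(y)$, $e^{itH}$, to $V(\lambda)$ with finitely supported $\lambda$, and to $V(c^L)$. We keep the same symbols, and write $V(c)$ for the last operator.

Since $\|(e^{itH}-1)\xi\|^2\le2|t|\,\|H^{1/2}\xi\|^2$, the group $e^{itH}$ is strongly continuous on $\HH$. We obtain commuting operators $H\ge0$ and $P$ on $\HH$, and we put $H(\lambda)=V(\lambda)^*HV(\lambda)$. By Fourier transformation and the same bound, continuous functions of $H(\lambda)$ that vanish at infinity act on sequences term by term. If $\Omega$ is the class of $(\Omega_L)$, then $\mu$ is the spectral measure of $(H,P)$ in $\Phi\Omega$, because the two measures have the same Fourier transform.

Let $\HH^G$ be the closed subspace generated by the sequences in $\HH_L^G$. Let $P_0$ be the projection onto the vectors of $\HH^G$ that are invariant under all $e^{itH}$ and $U(y)$. Its range contains $\Omega$, but it may be much larger than $\C\Omega$. We set
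\[
J=\Phi P_0,\qquad \vartheta_{t,y}(X)=e^{itH}U(y)XU(y)^*e^{-itH},\qquad\vartheta_t=\vartheta_{t,0}.
\]
Finally, $\Pi_\varepsilon$ is the spectral projection of $(H,P)$ for the graph of $\varepsilon$.

Theorem \ref{main} will be deduced from the following statement.

\begin{theorem}\label{key}
There are constants $\kappa>0$ and $C_0<\infty$ with the following property. For every unit vector $\nu\in\R^3$ there are self-adjoint operators $Z_0$ and $Z=(Z_1,Z_2,Z_3)$ on $\HH$, each of norm at most $C_0$ and commuting with $H$ and $P$, such that:
\begin{itemize}
\item[(i)] $(Z_0+\nabla\varepsilon(P)\cdot Z)\,\Pi_\varepsilon=0$ for every real $\varepsilon\in C^1(\T^3)$;
\item[(ii)] $Z_0,\dots,Z_3$ commute with $JJ^*$;
\item[(iii)] $1_{(-\kappa,\kappa)}(\nu\cdot Z)\,J=0$.
\end{itemize}
\end{theorem}

We also need a bound on the distribution of the momentum.

\begin{lemma}\label{density}
There is a constant $C_\Phi$ such that $\|1_S(P)J\|^2\le C_\Phi|S|$ for every Borel set $S\subset\T^3$.
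\end{lemma}

\begin{proof}
Let $F(p)=\sum_ya_ye^{-ip\cdot y}$ be a trigonometric polynomial and put $\Phi_y=\vartheta_{0,y}(\Phi)$. Then $F(P)J=XP_0$ with $X=\sum_ya_y\Phi_y$. The operators $V(\lambda)$ commute with each other and with the fermion fields, and $O$ is odd. Hence $\Phi_y^*$ anticommutes with $\Phi_{y'}$ when $|y-y'|$ exceeds a fixed constant. It follows that
\[
\|X\|^2\le\|X^*X+XX^*\|\le C_\Phi\sum_y|a_y|^2=C_\Phi\int|F|^2dp .
\]
Thus the spectral measure of $P$ in $J\xi$ is at most $C_\Phi\|\xi\|^2dp$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Whitney's theorem \cite[3.1.16]{Fe} states that a function which is differentiable at every point of a measurable set agrees on that set with a $C^1$ function, outside a subset of arbitrarily small measure. The two gradients agree almost everywhere on the set of coincidence. In view of lemma \ref{density}, we may therefore assume that $\varepsilon\in C^1(\T^3)$.

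For a Borel set $S\subset\R^3$ of velocities, let $\Pi_S$ be the product of $\Pi_\varepsilon$ and the spectral projection of $P$ for $\{p\in N:\nabla\varepsilon(p)\in S\}$. We have to show that $\Pi_{\R^3}J=0$.

Let $S,S'$ have diameter at most $\eta$, and let $w\in S$, $w'\in S'$ be distinct. Apply theorem \ref{key} with $\nu=(w-w')/|w-w'|$, and put $T=\Pi_SJJ^*\Pi_{S'}$. By (i),
\[
\|(Z_0+w\cdot Z)T\|\le3C_0\eta\|T\|,\qquad\|T(Z_0+w'\cdot Z)\|\le3C_0\eta\|T\| .
\]
By (ii), $T$ commutes with $Z_0,\dots,Z_3$. The projection in (iii) commutes with $\Pi_S$, so it annihilates $T$. Subtracting the two operators above, we find
\[
\kappa|w-w'|\,\|T\|\le\|((w-w')\cdot Z)\,T\|\le6C_0\eta\|T\| .
\]
Thus $T=0$ as soon as $|w-w'|>6C_0\eta/\kappa$. By subdivision, $\Pi_SJJ^*\Pi_{S'}=0$ for any two disjoint compact sets. By exhaustion, the same holds for two disjoint half-open cubes.

Now partition $\R^3$ into half-open cubes $S$ of side $\eta$. Only finitely many of them meet the range of $\nabla\varepsilon$, and $\Pi_{\R^3}JJ^*\Pi_{\R^3}$ is block diagonal. Lemma \ref{density} gives
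\[
\|\Pi_{\R^3}J\|^2=\max_S\|\Pi_SJ\|^2\le C_\Phi\max_S|\{p\in N:\nabla\varepsilon(p)\in S\}| .
\]
By \eqref{curved}, the image under $\nabla\varepsilon$ of Lebesgue measure on $N$ has no atoms. The right side therefore tends to zero with $\eta$.
\end{proof}

The rest of the paper is devoted to theorem \ref{key}. Assertion (i) is kinematical and holds for the large scale averages of any bounded sequence of operators (section \ref{kin}). The dynamical input is collected in section \ref{fund}. In section \ref{secii} we choose the sequence and prove (ii). Assertion (iii) says that the electric field of the particle can be detected at infinity; it is proved in section \ref{seciii}.

\subsection{Proof of (i) of theorem \ref{key}}\label{kin}

Let $W_R$, $R=1,2,\dots$, be self-adjoint operators on $\HH$ with $\|W_R\|\le1$. For real $\zeta\in C_0^\infty(\R\times\R^3)$ we put
\[
W_R(\zeta)=R^{-4}\sum_{y\in\Z^3}\int\zeta(s/R,y/R)\,\vartheta_{s,y}(W_R)\,ds .
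\]
Let $W(\zeta)$ be the weak limit of $W_R(\zeta)$ along a fixed free ultrafilter on the integers $R$. It is self-adjoint and linear in $\zeta$, and $\|W(\zeta)\|\le\|\zeta\|_{L^1}$.

Applying $\vartheta_{s,y}$ to $W_R(\zeta)$ amounts to translating $\zeta$ by $(s,y)/R$. Hence, for fixed $(s,y)$,
\begin{equation}\label{slow}
\|\vartheta_{s,y}(W_R(\zeta))-W_R(\zeta)\|=O(1/R),
\end{equation}
and $W(\zeta)$ commutes with $H$ and $P$.

We shall take $Z_j=W(\partial_j\zeta)$, $j=0,\dots,3$, for a suitable $\zeta$, where $\partial_0$ is the time derivative. Assertion (i) is then the following lemma.

\begin{lemma}
For every real $\varepsilon\in C^1(\T^3)$ we have $\big(W(\partial_0\zeta)+\nabla\varepsilon(P)\cdot W(\nabla\zeta)\big)\Pi_\varepsilon=0$.
\end{lemma}

\begin{proof}
On $\Ran\Pi_\varepsilon$ we have $e^{isH}=e^{is\varepsilon(P)}$. Differentiating $\Pi_\varepsilon\vartheta_s(W_R(\zeta))\Pi_\varepsilon$ at $s=0$, we get
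\[
-\Pi_\varepsilon W_R(\partial_0\zeta)\Pi_\varepsilon=\Pi_\varepsilon\,iR[\varepsilon(P),W_R(\zeta)]\,\Pi_\varepsilon .
\]
So it suffices to prove that
\begin{equation}\label{semicl}
\big\|iR[\varepsilon(P),W_R(\zeta)]-W_R(\nabla\zeta)\cdot\nabla\varepsilon(P)\big\|\to0 .
\end{equation}
For $\varepsilon(p)=e^{-ip\cdot y}$ this follows from $[U(y),X]=(\vartheta_{0,y}(X)-X)U(y)$ and Taylor's formula for $\zeta$. Trigonometric polynomials are dense in $C^1(\T^3)$. Hence \eqref{semicl} follows in general once we know that
\begin{equation}\label{lip}
R\,\|[\varepsilon(P),W_R(\zeta)]\|\le C_\zeta\|\nabla\varepsilon\|_\infty .
\end{equation}

To prove \eqref{lip}, divide $\T^3$ into cubes of side $2\pi/R$, indexed by $k\in(\Z/R\Z)^3$. Let $p_k$ be their centres and $\pi_k$ the corresponding spectral projections of $P$. Let $n$ be the distance between $k$ and $l$ in the maximum norm. Suppose that $n\ge2$ and that the maximum is attained in the direction $j$. With $z_k=e^{-ip_{k,j}}$ we have $\|(U(\hat\jmath)-z_k)\pi_k\|\le\pi/R$ and $|z_k-z_l|\ge4n/R$. Therefore, for any bounded $X$,
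\[
\|\pi_k[U(\hat\jmath),X]\pi_l\|\ge\frac{4n-2\pi}R\|\pi_kX\pi_l\|\ge\frac n{2R}\|\pi_kX\pi_l\| .
\]
The fivefold commutator of $U(\hat\jmath)$ with $W_R(\zeta)$ involves a fifth difference of $\zeta$, so its norm is $O(R^{-5})$. It follows that $\|\pi_kW_R(\zeta)\pi_l\|\le C_\zeta(1+n)^{-5}$ for all $k,l$. Consequently
\[
\|\pi_k[\varepsilon(P),W_R(\zeta)]\pi_l\|\le C_\zeta\|\nabla\varepsilon\|_\infty R^{-1}(1+n)^{-4},
\]
and Schur's test gives \eqref{lip}.
\end{proof}

\subsection{Fundamental estimates}\label{fund}

The four lemmas of this section concern a finite torus and do not use the preceding constructions. Their constants are independent of $L$.

We begin with the fermion determinant. Let $t\ge2$, let $(A_s)_{0\le s\le t}$ be a continuous path in $\mathcal A$, let $g\in U(1)^\Lambda$, and let $u:\Lambda\to\R$ satisfy $\|u\|_\infty\le m/2$. For $z\in[-1,1]$, let $K_z(s,s')$ be the propagator of the equation
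\begin{equation}\label{ode}
\phi'(s)=-(h(A_s)+zu)\phi(s)
\end{equation}
in $\ell^2(\Lambda;\C^4)$. We define
\[
M_z=gK_z(t,0),\qquad\Delta(z)=e^{2tz\sum_xu(x)}\prod_xg(x)^{-2}\,\det(1+M_z).
\]

\begin{lemma}\label{det}
We have $\Delta(0)>0$ and
\[
|\Delta(1)|\le\Delta(0)\exp\big(C_1t\|\nabla u\|^2+C_1L^3t^2e^{-mt/4}\big),
\]
where $C_1$ depends only on $m$ and $r$.
\end{lemma}

\begin{proof}
\emph{Step 1: the Green function.}
We impose the boundary condition $\phi(0)=-g\phi(t)$, and write $|s-s'|_t$ for the distance on the circle $\R/t\Z$. Suppose that $\phi$ solves \eqref{ode} away from a point $s'$, where it jumps by a vector $\xi$. Put
\[
w(s)=\tfrac m4|s-s'|_t,\qquad Q(s)=e^{2w(s)}\langle\phi(s),\beta\phi(s)\rangle,\qquad b=\sup_se^{w(s)}\|\phi(s)\| .
\]
Since $g$ commutes with $\beta$, we have $Q(0)=Q(t)$. By \eqref{dirac}, almost everywhere,
\[
Q'\le\big(\tfrac m2-2m+m\big)e^{2w}\|\phi\|^2=-\tfrac m2e^{2w}\|\phi\|^2 .
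\]
Integrating around the circle gives
\[
\frac m2\int_0^te^{2w}\|\phi\|^2ds\le Q(s'+0)-Q(s'-0)\le\|\xi\|^2+2b\|\xi\| .
\]
The coefficients of \eqref{ode} are bounded, and every point of the circle is an endpoint of a unit interval whose interior avoids $s'$. Hence $b^2\le C\int e^{2w}\|\phi\|^2ds$, and we conclude that $b\le C\|\xi\|$.

The case $\xi=0$ shows that $1+M_z$ is invertible, so $\Delta(z)\ne0$. The operator $\partial_s+h(A_s)+zu$ then has an inverse $G$, with kernel
\begin{equation}\label{green}
G(s,s')=1_{s>s'}K_z(s,s')-K_z(s,0)(1+M_z)^{-1}gK_z(t,s').
\end{equation}
The bound on $b$ says that
\begin{equation}\label{decay}
\|G(s,s')\|\le Ce^{-m|s-s'|_t/4}.
\end{equation}

\emph{Step 2: symmetry.}
By \eqref{dirac}, $\alpha_5M_{-z}\alpha_5=(M_z^*)^{-1}$. Since $\tr h(A)=0$, we also have $\det M_z=e^{-4tz\sum u}\prod g^4$. These two facts give $\Delta(-z)=\overline{\Delta(z)}$.

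In particular $\Delta(0)$ is real. It never vanishes, it depends continuously on the path and on $g$, and it is positive for $A_s=0$ and $g=1$. So $\Delta(0)>0$. Moreover $\log|\Delta(z)|$ is even in $z$, and it only remains to bound its second derivative.

\emph{Step 3: the second derivative.}
Duhamel's formula and \eqref{green} give
\[
\partial_z\log\det(1+M_z)=\int_0^t\tr\big(uG(s-0,s)\big)ds .
\]
Since $\partial_zG=-GuG$, we obtain
\[
\partial_z^2\log\Delta=-\int_0^t\!\!\int_0^t\tr(uXuY)\,ds\,ds',\qquad X=G(s,s'),\quad Y=G(s',s).
\]
We use the identity
\begin{equation}\label{ward}
2\tr(uXuY)=\tr([u,X][u,Y])+\tr(u^2XY)+\tr(u^2YX).
\end{equation}
By \eqref{green}, the product $G(s',s)G(s,s')$ is locally constant in $s\neq s'$. It takes the same value at $s=0$ and $s=t$, because $G(0,s')=-gG(t,s')$ and $G(s',t)=-G(s',0)g$. We may thus evaluate it at the point opposite to $s'$ on the circle. Then \eqref{decay} gives $\|YX\|\le Ce^{-mt/4}$, and the same holds for $XY$. The last two terms of \eqref{ward} therefore contribute at most $CL^3t^2e^{-mt/4}$.

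Since $u$ commutes with $g$, we have $[u,G]=G[h,u]G$. The Hilbert--Schmidt norm of $[h(A),u]$ is at most $C\|\nabla u\|$. Hence, by \eqref{decay},
\[
\|[u,G(s,s')]\|_{\rm HS}\le C\|\nabla u\|e^{-m|s-s'|_t/8}.
\]
The first term of \eqref{ward} thus contributes at most $Ct\|\nabla u\|^2$.
\end{proof}

The next lemma expresses the absence of screening. Inequality \eqref{coulomb} says that a weak external charge costs at least a fixed fraction of its Coulomb energy.

\begin{lemma}\label{energy}
If $\|u\|_\infty\le m/2$, then on $\HH_L$
\begin{equation}\label{insul}
H+\rho(u)\ge-C_1\|\nabla u\|^2 .
\end{equation}
In particular $H\ge0$, and \eqref{comp} holds. If $|q|\,\|u\|_\infty\le m/2$ and $\lambda\in\mathcal A$, then on $\HH_L^G$
\begin{equation}\label{coulomb}
H(\lambda)\ge(\lambda,\nabla u)-\big(\tfrac12+C_1q^2\big)\|\nabla u\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The Feynman--Kac formula and the method of images for \eqref{bloch} give
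\begin{multline*}
\operatorname{Tr}_{\HH_{L,\chi}}e^{-t(\widehat H+\rho(u))}
=\int_{\mathcal D}dA\int_\Gamma d(a,g)\,\chi(a,g)\\
\times\int d\mathcal W^t_{A,A-a}\ e^{-\frac12\int_0^t\|dA_s\|^2ds}\ \tr_{\mathcal F}\big(\mathcal T_t\,\hat g^{-1}\big).
\end{multline*}
Here $d(a,g)$ is a Haar measure, independent of $\chi$ and $u$, and $\mathcal W^t_{A,A-a}$ is the unnormalized conditional Wiener measure. The matrix $\mathcal T_s$ solves $\mathcal T_s'=-\mathcal T_s(\psi^*h(A_s)\psi+\rho(u))$ with $\mathcal T_0=1$. The integral converges absolutely, because the heat kernel is Gaussian in $a$ and $\|dA\|^2$ is positive definite on $\mathcal A_T$.

The trace over $\mathcal F$ of the second quantization of a matrix $M$ is $\det(1+M)$. Hence the last factor is $\Delta(1)$, formed with the reversed path and with $g^{-1}$ in place of $g$. For $u=0$ it is the corresponding $\Delta(0)$, which is positive. Lemma \ref{det} now gives, as $t\to\infty$ with $L$ fixed,
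\[
\operatorname{Tr}_{\HH_{L,\chi}}e^{-t(\widehat H+\rho(u))}\le e^{C_1t\|\nabla u\|^2+o(1)}\operatorname{Tr}_{\HH_{L,1}}e^{-t\widehat H}.
\]
This proves \eqref{insul} in every sector. The case $u=0$ gives $H\ge0$. Then \eqref{comp} follows from $H(\pm\lambda)\ge0$ and $H(\lambda)+H(-\lambda)=2H+\|\lambda\|^2$.

On $\HH_L^G$, Gauss' law and \eqref{Hlambda} give
\[
H(\lambda)=H(\lambda-\nabla u)+\rho(qu)+(\lambda,\nabla u)-\tfrac12\|\nabla u\|^2 .
\]
On $\HH_L$, the sum of the first two terms is unitarily equivalent to $H+\rho(qu)$. So \eqref{coulomb} follows from \eqref{insul}.
\end{proof}

A field of size $R^{-2}$ in a region of diameter $R$ has $\|\lambda\|^2$ of order $1/R$. The next lemma controls the effect of such fields over times of order $R$.

\begin{lemma}\label{cont}
Let $M,R\ge1$. For $k=1,2,3$, suppose that $|t_k|\le MR$, $R\|\lambda_k\|^2\le M$ and $R\|\lambda_k'\|^2\le M$. Then
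\[
\Big\|\Big(\prod_{k=1}^3e^{it_kH(\lambda_k)}-\prod_{k=1}^3e^{it_kH(\lambda'_k)}\Big)(RH+1)^{-1/2}\Big\|
\le C_M\max_k\big(R\|\lambda_k-\lambda_k'\|^2\big)^{1/4}.
\]
\end{lemma}

\begin{proof}
Put $B=RH+1$, and let $R\|\lambda\|^2\le M$ and $R\|\lambda'\|^2\le M$. Conjugating \eqref{comp}, we also have $H\le2H(\lambda)+\|\lambda\|^2$. So $B$ and $RH(\lambda)+1$ are comparable as forms, and
\begin{equation}\label{unif}
\|B^{1/2}e^{itH(\lambda)}B^{-1/2}\|\le C_M\quad\text{for all }t .
\end{equation}
For any $f\neq0$, the inequality $H(sf)\ge0$ with $s=\pm R^{-1/2}\|f\|^{-1}$ gives $\pm E(f)\le R^{-1/2}\|f\|B$. Hence
\[
\pm(H(\lambda')-H(\lambda))\le C_MR^{-1/2}\|\lambda-\lambda'\|\,B .
\]
For $\xi$ in the form domain, we differentiate $\langle e^{isH(\lambda)}\xi,e^{isH(\lambda')}\xi\rangle$ in $s$ and use \eqref{unif}. This yields
\[
\|(e^{itH(\lambda)}-e^{itH(\lambda')})\xi\|^2\le C_M|t|R^{-1/2}\|\lambda-\lambda'\|\,\|B^{1/2}\xi\|^2 .
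\]
The lemma follows by changing one factor at a time and using \eqref{unif} again.
\end{proof}

The last estimate is a Lieb--Robinson bound. It is proved in appendix \ref{app}.

\begin{lemma}\label{LR}
There are constants $C$ and $v>0$ such that, for all $\varphi,\lambda\in\mathcal A$ and $t\in\R$,
\begin{align*}
\|[\vartheta_t(V(\lambda)),V(\varphi)]\|&\le C\sum_{b,b'}|\lambda_b|\,|\varphi_{b'}|\,e^{v|t|-|b-b'|},\\
\|[\vartheta_t(\psi_x^\sharp),V(\varphi)]\|&\le C\sum_{b'}|\varphi_{b'}|\,e^{v|t|-|x-b'|}.
\end{align*}
\end{lemma}

For finitely supported fields, the norm bounds of lemmas \ref{cont} and \ref{LR} pass to $\HH$. So does \eqref{comp}, and \eqref{coulomb} passes to $\HH^G$, since both can be written as inequalities for resolvents. By dominated convergence, lemma \ref{LR} also holds on $\HH$ for $\lambda=c-f$, with $f$ and $\varphi$ finitely supported. From now on we work on $\HH$.

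\subsection{Proof of (ii) of theorem \ref{key}}\label{secii}

Let $\mathcal K$ be an open ball or a bounded open spherical shell whose closure does not contain the origin. We denote by $c[\mathcal K]$ the restriction of $c$ to the links with base point in $R\mathcal K$. Its dependence on $R$ is not indicated.

For any field $f$, the number $R\|f\|^2$ is the squared $L^2(\R^3)$ norm of the step function $x\mapsto R^2f_{\lfloor Rx\rfloor}$. By hypothesis \ref{Hdress},
\begin{equation}\label{scal}
R^2c[\mathcal K]_{\lfloor R\,\cdot\,\rfloor}\to c_\infty1_{\mathcal K}\quad\text{in }L^2(\R^3).
\end{equation}
We write $f^y$ for the translate of $f$ by $y\in\Z^3$.

\medskip\noindent\emph{The observable.}
Choose $x_0$ with $c_\infty(x_0)\neq0$. Choose $0<\ell\le|x_0|/4$ such that $c_\infty(x)\cdot c_\infty(x_0)>0$ on the ball $B(x_0,\ell)$. Our test field is
\[
\varphi=-c[B(x_0,\ell)].
\]
Let $u\in C_0^\infty(\R^3)$ be equal to $c_\infty(x_0)\cdot x$ near the closure of this ball. We apply \eqref{coulomb} with the function $y\mapsto-\theta R^{-1}u(y/R)$, which is allowed for large $R$. After multiplication by $R$, the right side of \eqref{coulomb} with $\lambda=\varphi$ tends to
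\[
\theta\int_{B(x_0,\ell)}c_\infty(x)\cdot c_\infty(x_0)\,dx-\theta^2\big(\tfrac12+C_1q^2\big)\int|\nabla u|^2dx .
\]
This is positive for small $\theta>0$. Hence there are constants $\gamma>0$ and $M\ge1$ such that, for large $R$,
\begin{equation}\label{gap}
RH(\varphi)\ge\gamma\ \text{ on }\HH^G,\qquad R\,\|c[B(x_0,2\ell)]\|^2\le M .
\end{equation}

We introduce three parameters $\tau,\delta,D$, subject to
\[
0<\delta\le\tau,\qquad(2v+2)\tau\le\ell,\qquad\tau M\le\tfrac12,\qquad D\ge|x_0| .
\]
They will be fixed in section \ref{seciii}. With $\operatorname{Im}X=(X-X^*)/2i$, we define
\begin{gather*}
X(t)=e^{itH}e^{-itH(\varphi)}=\vartheta_t(V(-\varphi))V(\varphi),\\
W_R=\frac1{\tau R}\int_0^{\tau R}\operatorname{Im}X(t)\,dt .
\end{gather*}
The phase of $X(t)$ measures the change of energy caused by the test field. In its original position, $\varphi$ cancels the field of the electron and lowers the energy. When it is moved far away, it raises the energy. Assertion (iii) will come from this change of sign.

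For a finitely supported field $f$ we have
\begin{equation}\label{Xf}
V(f)^*\vartheta_{s,y}(X(t))V(f)=e^{i(s+t)H(f)}e^{-itH(f+\varphi^y)}e^{-isH(f)}=:X_f(t,s,y).
\end{equation}

\medskip\noindent\emph{The operators $Z_j$.}
Theorem \ref{key} is unchanged under $\nu\to-\nu$, so we assume $\nu\cdot x_0\ge0$. Let $\zeta_0\ge0$ be smooth, of integral one, and supported in $\{(\sigma,x):|\sigma|\le\delta,\ |x|\le\delta\}$. We put
\[
\zeta_a(\sigma,x)=\zeta_0(\sigma,x-a\nu),\qquad\zeta=\int_0^D\zeta_a\,da,\qquad Z_j=W(\partial_j\zeta).
\]
Then $\|Z_j\|\le C_0:=D\max_j\|\partial_j\zeta_0\|_{L^1}$, and
\begin{equation}\label{nuZ}
\nu\cdot Z=W(\zeta_0)-W(\zeta_D).
\end{equation}
All these test functions are supported in the tube
\[
\mathcal O=\{(\sigma,x):|\sigma|\le\delta,\ \operatorname{dist}(x,[0,D]\nu)\le\delta\}.
\]
For $\eta$ supported in $\mathcal O$, we say that $\mathcal K$ \emph{covers} $\eta$ if it contains the ball $B(x_0+x,\ell+(2v+1)\tau)$ for every $(\sigma,x)\in\operatorname{supp}\eta$. These balls stay at distance at least $|x_0|/2$ from the origin. In particular, the shell $|x_0|/4<|x|<2|x_0|+D$ covers every such $\eta$.

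\begin{lemma}\label{inter}
Let $\eta$ be a real test function supported in $\mathcal O$, and put $\widetilde W(\eta)=V(c)^*W(\eta)V(c)$.
\begin{itemize}
\item[(a)] If $\mathcal K$ covers $\eta$ and $f=c[\mathcal K]$, then $\widetilde W(\eta)$ is the weak limit of $V(f)^*W_R(\eta)V(f)$.
\item[(b)] $\widetilde W(\eta)$ commutes with $P_0$, and $W(\eta)J=J\widetilde W(\eta)$.
\end{itemize}
\end{lemma}

\begin{proof}
The operator $W_R(\eta)$ is a superposition, with bounded total weight, of products of two operators $\vartheta_s(V(\pm\varphi^y))$ with $|s|\le2\tau R$. The field $c-f$ vanishes within distance $(2v+1)\tau R$ of the support of $\varphi^y$. Lemma \ref{LR} therefore gives
\[
\|[W_R(\eta),V(c-f)]\|=O(e^{-\tau R/2}),
\]
which proves (a). For the same reason $\|[W_R(\eta),O]\|\to0$, so that $W(\eta)\Phi=\Phi\widetilde W(\eta)$.

Since $\widetilde W(\eta)$ is self-adjoint, (b) will follow if we show that it maps $\Ran P_0$ into itself. Let $Y_R=V(f)^*W_R(\eta)V(f)$. By \eqref{Xf}, $Y_R$ preserves $\HH^G$, and hence so does $\widetilde W(\eta)$.

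For fixed $s$, \eqref{slow} gives $\|[e^{isH(f)},Y_R]\|\to0$. As $R\to\infty$ we have $\|f\|\to0$, so lemma \ref{cont}, used at scale one, shows that $e^{\pm isH(f)}\to e^{\pm isH}$ strongly. Therefore $\widetilde W(\eta)$ commutes with $e^{isH}$.

For fixed $y$, \eqref{slow} gives
\[
U(y)Y_RU(y)^*=V(f^y)^*W_R(\eta)V(f^y)+O(1/R).
\]
By \eqref{scal} and the continuity of translations in $L^2$, we have $R\|f^y-f\|^2\to0$. Let $\xi\in\Ran P_0$, so that $(RH+1)^{-1/2}\xi=\xi$. Lemma \ref{cont}, applied to \eqref{Xf} and to its adjoint, gives $\|U(y)Y_R\xi-Y_R\xi\|\to0$. Thus $\widetilde W(\eta)\xi$ is translation invariant.
\end{proof}

By (b) and its adjoint, $W(\eta)JJ^*=J\widetilde W(\eta)J^*=JJ^*W(\eta)$. Taking $\eta=\partial_j\zeta$ proves (ii).\qed

\subsection{Proof of (iii) of theorem \ref{key}}\label{seciii}

In this section $\xi$ is a unit vector in $\Ran P_0$. The constants $C$ are independent of $\xi,\nu,\tau,\delta,D$ and $R$. By \eqref{comp}, the mean value of $H(\lambda)$ in $\xi$ is at most $\|\lambda\|^2$. Since $H(\lambda)\ge0$, this implies
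\begin{equation}\label{small}
\begin{split}
|\langle\xi,(e^{-itH(\lambda)}-1)\xi\rangle|&\le|t|\,\|\lambda\|^2,\\
\|(e^{-itH(\lambda)}-1)\xi\|^2&\le2|t|\,\|\lambda\|^2 .
\end{split}
\end{equation}
We shall also use
\begin{equation}\label{kk}
\frac1{\tau R}\int_0^{\tau R}\sin(tH(\lambda))\,dt=k(\tau RH(\lambda)),\qquad k(z)=\frac{1-\cos z}z .
\end{equation}
The function $k$ is nonnegative on $[0,\infty)$, and $k(z)\ge z/3$ on $[0,1]$.

\begin{lemma}\label{near}
If $\delta$ is small enough, depending on $\tau$, then $\langle\xi,\widetilde W(\zeta_0)\xi\rangle\ge-C\tau^{3/2}$.
\end{lemma}

\begin{proof}
The ball $\mathcal K=B(x_0,\ell+(2v+2)\tau)$ covers $\zeta_0$. Let $f=c[\mathcal K]$. By \eqref{gap}, $R\|f\|^2\le M$. By \eqref{scal}, $R\|f+\varphi\|^2$ tends to the integral of $|c_\infty|^2$ over $\mathcal K\setminus B(x_0,\ell)$, which is at most $C\tau$. By continuity of translations in $L^2$, for small $\delta$ and large $R$ we get
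\[
R\|f+\varphi^y\|^2\le C\tau\quad\text{for all }|y|\le\delta R .
\]
We also require $\delta\le\tau^3$.

Let $|s|\le\delta R$, $|y|\le\delta R$ and $0\le t\le\tau R$. By \eqref{Xf} and \eqref{small}, replacing $s$ by $0$ changes $\langle\xi,X_f(t,s,y)\xi\rangle$ by at most $C\delta^{1/2}\le C\tau^{3/2}$. Next,
\begin{align*}
\langle\xi,X_f(t,0,y)\xi\rangle={}&\langle\xi,e^{itH(f)}\xi\rangle+\langle\xi,(e^{-itH(f+\varphi^y)}-1)\xi\rangle\\
&+\langle(e^{-itH(f)}-1)\xi,(e^{-itH(f+\varphi^y)}-1)\xi\rangle .
\end{align*}
By \eqref{small}, the last two terms are bounded by
\[
t\|f+\varphi^y\|^2+2t\|f\|\,\|f+\varphi^y\|\le C\tau^{3/2}.
\]
By \eqref{kk}, the imaginary part of the first term has a nonnegative average over $t$. We conclude by lemma \ref{inter} (a).
\end{proof}

\begin{lemma}\label{far}
We have $\langle\xi,\widetilde W(\zeta_D)\xi\rangle\le-\gamma\tau/6+C/D$.
\end{lemma}

\begin{proof}
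The ball $\mathcal K=B(x_0+D\nu,2\ell)$ covers $\zeta_D$ and lies in $\{|x|\ge D/2\}$. So $f=c[\mathcal K]$ satisfies $R\|f\|^2\le CD^{-4}$ for large $R$. By lemma \ref{cont}, replacing $f$ by $0$ changes $\langle\xi,X_f(t,s,y)\xi\rangle$ by at most $C/D$. Since $\xi$ is invariant under translations in space and time,
\[
\langle\xi,X_0(t,s,y)\xi\rangle=\langle\xi,e^{-itH(\varphi)}\xi\rangle .
\]
The average over $t$ of the imaginary part is $-\langle\xi,k(\tau RH(\varphi))\xi\rangle$.

By \eqref{gap}, the spectral measure of $\tau RH(\varphi)$ in $\xi$ is supported in $[\gamma\tau,\infty)$ and has mean at most $\tau M\le\frac12$. It therefore gives mass at least $\frac12$ to $[\gamma\tau,1]$. Hence $\langle\xi,k(\tau RH(\varphi))\xi\rangle\ge\gamma\tau/6$, and we conclude by lemma \ref{inter} (a).
\end{proof}

We now choose $\tau$ small, then $\delta$ small and $D$ large, all independently of $\nu$. Lemmas \ref{near} and \ref{far} give
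\[
\widetilde Z:=\widetilde W(\zeta_0)-\widetilde W(\zeta_D)\ge\kappa:=\gamma\tau/12\quad\text{on }\Ran P_0 .
\]
By \eqref{nuZ} and lemma \ref{inter} (b), $\widetilde Z$ commutes with $P_0$ and $(\nu\cdot Z)J=J\widetilde Z$. A bounded operator that intertwines two self-adjoint operators also intertwines their spectral projections. Thus
\[
1_{(-\kappa,\kappa)}(\nu\cdot Z)J=\Phi P_0\,1_{(-\kappa,\kappa)}(\widetilde Z)=0 .
\]
This proves (iii) and completes the proof of theorem \ref{key}.\qed

\appendix

\section{Finite speed of propagation}\label{app}

We prove lemma \ref{LR}. The argument is the one used for anharmonic lattices in \cite{NRSS}, with the fermionic term in the role of the bounded perturbation. We take $t\ge0$ and $\varphi\neq0$; negative times are treated in the same way.

For a bounded operator $X$ put $n_t(X)=\|[\vartheta_t(X),V(\varphi)]\|$. Since $V(\varphi)$ is unitary, $n_t(X^*)=n_t(X)$. Moreover $n_t(XY)\le n_t(X)\|Y\|+\|X\|n_t(Y)$. We define
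\begin{gather*}
w(x)=\sum_{b'}|\varphi_{b'}|e^{-|x-b'|},\\
F(t)=\max_x\ w(x)^{-1}\max\big\{n_t(\psi_x^\sharp),\ n_t(V(q\delta_{x,j}))\big\},
\end{gather*}
where the inner maximum runs over the components of $\psi_x$ and over $j$. For $b=(x,j)$ we write $w(b)=w(x)$. Note that $w(y)\le e^{|x-y|}w(x)$.

The fermionic term has the form
\[
H_f:=\psi^*h(A)\psi=(m+3r)\sum_x\psi_x^*\beta\psi_x+\sum_b(T_b+T_b^*),
\]
where $T_b$ is the product of $V(-q\delta_b)$ and a bounded bilinear expression in the fermion fields at the endpoints of $b$. Hence $n_t(T_b)\le Cw(b)F(t)$.

We have $[H,\psi_x]=-(h(A)\psi)_x$ and $n_0(\psi_x^\sharp)=0$. It follows that
\begin{equation}\label{A1}
n_t(\psi_x^\sharp)\le Cw(x)\int_0^tF(s)\,ds .
\end{equation}

We turn to $V(\lambda)$. Let $\omega=(d^*d)^{1/2}$ and $\Sigma_s=\sin(s\omega)/\omega$. The free evolution of $V(\lambda)$ is the Weyl operator
\[
X_s=e^{isH_{ph}}V(\lambda)e^{-isH_{ph}}=\exp i\big((\cos(s\omega)\lambda,A)+E(\Sigma_s\lambda)\big).
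\]
It commutes with the fermion fields, and $X_sV(f)X_s^*=e^{i(f,\Sigma_s\lambda)}V(f)$ for every $f\in\mathcal A$. The operator $d^*d$ is bounded and of finite range. The power series of $\Sigma_s$ therefore gives
\begin{equation}\label{A2}
|\Sigma_s(b,b')|\le Ce^{v_0s-2|b-b'|},\qquad s\ge0,
\end{equation}
for some $v_0>0$.

We can write $[H_f,X_s]=Q_sX_s$, where
\[
Q_s=H_f-X_sH_fX_s^*=\sum_b\Big((1-e^{-iq(\Sigma_s\lambda)_b})T_b+\text{h.c.}\Big)
\]
is bounded and self-adjoint. The function $s\mapsto Y_s=\vartheta_s(X_{t-s})$ is strongly differentiable, with $Y_s'=i\vartheta_s(Q_{t-s})Y_s$. Therefore
\[
\frac d{ds}[Y_s,V(\varphi)]=i\vartheta_s(Q_{t-s})[Y_s,V(\varphi)]+i[\vartheta_s(Q_{t-s}),V(\varphi)]Y_s .
\]
The first term on the right generates a unitary evolution, which does not change the norm. By variation of constants,
\[
n_t(V(\lambda))\le|(\varphi,\Sigma_t\lambda)|+2|q|\int_0^t\sum_b|(\Sigma_{t-s}\lambda)_b|\,n_s(T_b)\,ds .
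\]
Inserting \eqref{A2}, we obtain
\begin{equation}\label{A3}
n_t(V(\lambda))\le Ce^{v_0t}\Big(1+\int_0^te^{-v_0s}F(s)\,ds\Big)\sum_b|\lambda_b|w(b).
\end{equation}

Inequalities \eqref{A1} and \eqref{A3}, the latter with $\lambda=q\delta_b$, show that
\[
e^{-v_0t}F(t)\le C\Big(1+\int_0^te^{-v_0s}F(s)\,ds\Big).
\]
By Gronwall's lemma, $F(t)\le Ce^{vt}$ for some $v>v_0$ independent of $L$ and $\varphi$. This is the second bound of lemma \ref{LR}. Substituting it in \eqref{A3} gives the first.\qed

\end{document}
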